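# Optimal high-order random walks from any expander

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Mohanty and Yang turned an arbitrary expander graph into a bounded-degree simplicial complex whose down-up walk on faces of size $k$ has spectral gap exponentially small in $k$. Golowich improved the dependence on $k$ to $1/k^2$. We give an elementary construction, again from an arbitrary expander, with gap $(1-\varepsilon)/k$ at every level. This is optimal, including the leading constant. The complexes are regular and unweighted, and their swap walks expand arbitrarily well. They give bounded-degree double samplers without using algebraic high-dimensional expanders. We also prove that every complex built locally over a graph of large girth has gap $O(1/k^2)$, so the earlier approach cannot reach our bound.

## 1. Introduction

Let $X$ be a pure simplicial complex whose top faces have $K$ vertices, with a probability distribution on the top faces. We call $X$ *unweighted* if this distribution is uniform. We index faces by **size**: $X_k$ is the set of faces with $k$ vertices. A random element of $X_k$ is a uniform $k$-subset of a random top face.

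The maximal correlation of two finite random variables is
$$\rho(U,U')=\sup\{|\mathrm{Cov}(f(U),g(U'))| : \mathrm{Var}\,f(U)\le1,\ \mathrm{Var}\,g(U')\le1\}.$$
For $1\le\ell<k\le K$, let $T\in X_k$ be random and let $S$ be a uniform $\ell$-subset of $T$. The down-up walk $T\to S\to T'$ and the up-down walk $S\to T\to S'$ are positive semidefinite, and both have second eigenvalue $\rho(S,T)^2$. Their one-sided and two-sided spectral gaps therefore all equal
$$\mathrm{gap}_{k,\ell}=1-\rho(S,T)^2 .$$
Write $\mathrm{gap}_k=\mathrm{gap}_{k,k-1}$. Testing the indicator of $u\in T$, for a least likely vertex $u$, gives
$$\mathrm{gap}_{k,\ell}\le\frac{1-\ell/k}{1-k/|X_1|}.\tag{1}$$
So $\mathrm{gap}_k\le(1+o(1))/k$ in every growing family.

### Previous results

The problem studied in [LMY] is to transform an arbitrary $d$-regular expander, of spectral gap $\nu$, into a bounded-degree complex with large $\mathrm{gap}_k$ for all $k$. As formulated in [G21], the aim is the best dependence on $k$, and any degree bound independent of the size of the graph is allowed.

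| Source | Lower bound on $\mathrm{gap}_k$ |
|---|---|
| Liu–Mohanty–Yang [LMY], with a parameter $s\ge K$ | $\Omega\big(\nu/(d^2 s\,k^2 2^k)\big)$ |
| Alev–Lau [AL], for the same complex | $\Omega\big(\nu/(k2^k)\big)$ |
| Golowich [G21] | $\nu/\big((1+\log(K-1))\,k(k-1)\big)$ |
| **This paper** | $(1-\varepsilon)/k$ |

The first two rows use the two-sided gap of the graph. The factor $\nu$ can always be removed by powering the graph, so the real issue is the dependence on dimension.

The bound $(1-\varepsilon)/k$ is known for specific algebraic families, such as Ramanujan complexes [LSV] and coset complexes [KO18], through the local-to-global theorems of [DK, KO20]. Other sparse constructions with comparably strong local expansion [G23, DLW, HR, M] have unbounded degree. To my knowledge, Golowich's bound was the best known for a combinatorial construction of bounded degree.

### New results

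**Theorem 1.** Let $K\ge2$ and $0<\varepsilon<1$. Let $G=(V,E)$ be a $d$-regular graph whose random walk has second eigenvalue at most $1-\nu$, where $0<\nu\le1$. There is an explicit pure unweighted complex $X$ of dimension $K-1$ on the vertex set $V^t\times[Q]$, in which every vertex lies in exactly $D$ top faces. The constants $t,Q,D$ depend only on $K,\varepsilon,d,\nu$. Moreover:

**(a)** For all $1\le\ell<k\le K$,
$$\mathrm{gap}_{k,\ell}\ge(1-\varepsilon)(1-\ell/k).\qquad\text{In particular,}\quad \mathrm{gap}_k\ge\frac{1-\varepsilon}{k}.$$

**(b)** If $k+\ell\le K$, and $S,S'$ are uniformly random disjoint subsets of sizes $k,\ell$ of a random top face, then $\rho(S,S')\le\varepsilon$.

By (1), part (a) is optimal up to the factor $1-\varepsilon$. Part (b) says that all the swap walks of [AJT, DD] have second singular value at most $\varepsilon$.

The top faces at a vertex can be listed with a constant number of neighbour queries to $G$. Zig-zag expanders [RVW] therefore give a strongly explicit family, and random regular graphs give a probabilistic model.

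Bounded-degree *double samplers* [DK, DHKLT] were previously obtained only from algebraic high-dimensional expanders. The authors of [DHKLT] point out that no random construction was known; see also [DH, §9.1].

**Corollary 2.** Every bounded-degree regular expander family, explicit or random, yields bounded-degree double samplers with arbitrarily small error parameters.

Golowich gave reasons to expect that his construction is optimal among similar products. We prove that the order $1/k^2$ is a barrier for a much wider class.

**Theorem 3.** Let $X$ be a pure weighted complex, $R\ge1$ an integer, and $G$ a finite graph of girth greater than $4R+1$. Suppose that $\phi:X_1\to V(G)$ satisfies:

1. vertices in a common face have images at distance at most $R$;
2. the preimage of every ball of radius $R$ has probability at most $1/2$.

Then $\mathrm{gap}_k\le 27648/k^2$ for all $2\le k\le K$.

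The constant does not depend on $R$, the weights or the degree. For regular graphs of large girth, the theorem covers [LMY] and [G21] with $R=1$.

**Limitations.** Our degree is constant but enormous: $D\le(2d)^{\Lambda/\nu}$, where $\Lambda$ is an exponential tower of height $O(K^2/\varepsilon)$. The algebraic families have far smaller degree. We claim no bound on the expansion of links, and the proof does not use them.

### The idea

Run a random walk on $G$ and show player $i$ its position at a random time $x_i$, where $x_1<\dots<x_M$. We want any two disjoint teams of players to have almost uncorrelated views. There are two obstacles.

First, if $G$ has large girth, interleaved teams can reconstruct common parts of the walk. Section 2 chooses the times so that the teams cannot agree on which part to look at.

Second, the teams may learn common information about the times themselves. Section 3 removes this by running one walk for *every* outcome of the times, and showing each player its positions in shuffled order.

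Section 4 turns the players' views into a complex. Throughout, norms and inner products are those of $L^2$ of the relevant probability measure.

## 2. Choosing the times

The recursion below adapts the lower-bound construction of Bun, Nissim, Stemmer and Vadhan [BNSV] for the interior point problem in differential privacy. We need an $L^2$ statement, which we prove directly. Write $x_I=(x_i)_{i\in I}$.

**Lemma 4.** For all integers $M\ge1$ and $b\ge2$ there are an integer $N$, a finite set $\Omega$ with the uniform measure, and functions $x_1<\dots<x_M$ from $\Omega$ to $[N]$ with the following property. Let $I,J\subseteq[M]$ be disjoint, possibly empty. Let $\alpha\ge0$ be a function of $x_I$, and let $\beta\ge0$ be a function of $x_J$. Then for every $s\in[N]$,
$$\mathbb E\big[\alpha\beta\,\mathbf 1\{x_1\le s\le x_M\}\big]\le\frac{M}{\sqrt b}\,\|\alpha\|\,\|\beta\|.$$

*Proof.* For $M=1$, take $\Omega=[b]$, $N=b$ and $x_1(\omega)=\omega$. One of $\alpha,\beta$ is constant, and $\Pr[x_1=s]=1/b$. Cauchy–Schwarz gives the claim.

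Suppose $(\Omega,N,x)$ works for $M$. Put $\Omega'=\Omega\times[b]^{N+1}$, with elements $(\omega,y)$. Order the nonempty words over $[b]$ of length at most $N+1$ lexicographically, with each word preceding its extensions. Identify this ordered set with $[N']$. Define
$$x'_i=\text{the prefix of $y$ of length }x_i(\omega)\quad(i\le M),\qquad x'_{M+1}=y.$$
Then $x'_1<\dots<x'_{M+1}$.

Fix a word $s$, disjoint sets $I,J\subseteq[M+1]$, and functions $\alpha,\beta$. By symmetry, assume $M+1\notin J$. Let $m(y)$ be the length of the longest common prefix of $s$ and $y$.

The words with a given prefix form an interval. So $x'_1\le s\le x'_{M+1}$ implies that $x'_1$ is a prefix of $s$, and hence that $m(y)\ge x_1$. Thus
$$\mathbf 1\{x'_1\le s\le x'_{M+1}\}\le\mathbf 1\{x_1\le m(y)\le x_M\}+\mathbf 1\{m(y)>x_M\}.$$

For the first term, fix $y$. Then $m(y)$ is a constant, $\alpha$ is a function of $x_{I\setminus\{M+1\}}$, and $\beta$ is a function of $x_J$. The term vanishes unless $m(y)\in[N]$. By induction, followed by Cauchy–Schwarz in $y$, it contributes at most $(M/\sqrt b)\|\alpha\|\|\beta\|$.

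For the second term, fix $\omega$ and the first $x_M$ letters of $y$. This determines $\beta$. The event $m(y)>x_M$ requires the next letter of $y$ to match $s$, so it has conditional probability at most $1/b$. Hence $\|\beta\,\mathbf 1\{m(y)>x_M\}\|\le\|\beta\|/\sqrt b$, and this term contributes at most $\|\alpha\|\|\beta\|/\sqrt b$. ∎

The recursion has $N'\le b^{N+2}$ and $|\Omega'|=|\Omega|\,b^{N+1}$. This is the source of the tower.

## 3. Shuffled walks

Let $A_G$ be the adjacency matrix of $G$. For an integer $h\ge1$, put
$$P=\Big(\tfrac12\mathrm{Id}+\tfrac1{2d}A_G\Big)^h.$$
This is a symmetric stochastic matrix. Its norm on mean-zero functions is at most $\lambda:=(1-\nu/2)^h$.

Take $(\Omega,N,x)$ from Lemma 4 and let $t=|\Omega|$. A **seed** $\theta$ consists of the following independent choices:

- for each $\omega\in\Omega$, a $P$-walk $v^\omega_0,\dots,v^\omega_N$, specified by a uniform starting vertex and $hN$ uniform symbols from $[2d]$, one for each lazy step;
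- for each $i\in[M]$, a uniform bijection $\pi_i:[t]\to\Omega$.

Define $Z_i\in V^t$ by
$$Z_i(a)=v^{\omega}_{x_i(\omega)},\qquad\text{where }\omega=\pi_i(a).$$
So $Z_i$ is a random ordering of the multiset $\bar Z_i=\{v^\omega_{x_i(\omega)}:\omega\in\Omega\}$. Each $Z_i$ is uniform on $V^t$. There are $|V|^tW$ seeds, where
$$W=(t!)^M(2d)^{hNt}.$$
Hence each value of $Z_i$ arises from exactly $W$ seeds. The number $W$ does not depend on $|V|$.

**Proposition 5.** For all disjoint $I,J\subseteq[M]$,
$$\rho(Z_I,Z_J)\le\eta:=\lambda^2+M/\sqrt b .$$

*Proof.* Let $f(Z_I)$ and $g(Z_J)$ have mean zero. Given the walks, the $Z_i$ are independent uniform orderings of the $\bar Z_i$. Averaging $f$ and $g$ over these orderings preserves their means and $\mathbb E[fg]$, and does not increase their norms. We may therefore assume that $f$ is a function of $\bar Z_I$ and $g$ is a function of $\bar Z_J$.

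**Reindexing.** Let $v^1,\dots,v^t$ be independent stationary $P$-walks of length $N$. For a bijection $\sigma:[t]\to\Omega$, define the multisets
$$\bar Z_i^\sigma=\{v^a_{x_i(\sigma(a))}:a\in[t]\}.$$
For every fixed $\sigma$, their joint law is that of $(\bar Z_i)_i$. Put $F_\sigma=f(\bar Z^\sigma_I)$ and $F'_\sigma=g(\bar Z^\sigma_J)$, viewed as functions of $v^1,\dots,v^t$. Then for **every** $\sigma$,
$$\mathbb EF_\sigma=\mathbb EF'_\sigma=0,\qquad\|F_\sigma\|=\|f\|,\qquad\|F'_\sigma\|=\|g\|,\qquad\langle F_\sigma,F'_\sigma\rangle=\mathbb E[fg].\tag{2}$$
This is what the shuffling achieves. Note also that $F_\sigma$ depends on $\sigma$ only through $x_I\circ\sigma$, and $F'_\sigma$ only through $x_J\circ\sigma$.

**Martingale decomposition.** For $a\in[t]$ and $-1\le s\le N$, let $E_{a,s}$ be conditional expectation given $v^1,\dots,v^{a-1}$ and $v^a_0,\dots,v^a_s$. Set
$$\Delta_{a,s}=E_{a,s}-E_{a,s-1}\quad(0\le s\le N),\qquad\Delta_a=\sum_{s=0}^N\Delta_{a,s}.$$
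The $\Delta_{a,s}$ are mutually orthogonal projections that do not depend on $\sigma$. They sum to the identity on mean-zero functions. By (2),
$$\mathbb E[fg]=\sum_{a,s}\langle\Delta_{a,s}F_\sigma,\Delta_{a,s}F'_\sigma\rangle.$$

Fix $\sigma$ and $a$, and put $p=x_1(\sigma(a))\ge1$ and $q=x_M(\sigma(a))$. Since the walks are independent, $\Delta_aF_\sigma$ depends only on $v^1,\dots,v^{a-1}$ and $v^a_p,\dots,v^a_q$. So the terms with $s>q$ vanish.

The terms with $s<p$ sum to
$$\langle E_{a,p-1}\Delta_aF_\sigma,\ E_{a,p-1}\Delta_aF'_\sigma\rangle.$$
Fix $v^1,\dots,v^{a-1}$ and let $\psi(u)=\mathbb E[\Delta_aF_\sigma\mid v^a_p=u]$. This function has mean zero, and the Markov property gives $E_{a,p-1}\Delta_aF_\sigma=(P\psi)(v^a_{p-1})$. Hence
$$\|E_{a,p-1}\Delta_aF_\sigma\|\le\lambda\|\Delta_aF_\sigma\|,$$
and likewise for $F'_\sigma$. Summing over $a$ with Cauchy–Schwarz, we obtain, for every $\sigma$,
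$$|\mathbb E[fg]|\le\lambda^2\|f\|\|g\|+\sum_{a=1}^t\sum_{s=1}^N\mathbf 1\{x_1(\sigma(a))\le s\le x_M(\sigma(a))\}\,\|\Delta_{a,s}F_\sigma\|\,\|\Delta_{a,s}F'_\sigma\|.\tag{3}$$

**Averaging over $\sigma$.** Let $\sigma$ be uniformly random. Define nonnegative functions on $\Omega$ by
$$\alpha_{a,s}(\omega)^2=\mathbb E_\sigma\big[\|\Delta_{a,s}F_\sigma\|^2\mid\sigma(a)=\omega\big],\qquad\beta_{a,s}(\omega)^2=\mathbb E_\sigma\big[\|\Delta_{a,s}F'_\sigma\|^2\mid\sigma(a)=\omega\big].$$

Suppose $x_I(\omega)=x_I(\omega')$. Composing with the transposition $(\omega\ \omega')$ maps $\{\sigma:\sigma(a)=\omega\}$ bijectively to $\{\sigma:\sigma(a)=\omega'\}$. It preserves $x_I\circ\sigma$, and hence $F_\sigma$. So $\alpha_{a,s}$ is a function of $x_I$. In the same way, $\beta_{a,s}$ is a function of $x_J$.

The element $\sigma(a)$ is uniform in $\Omega$. By conditional Cauchy–Schwarz and Lemma 4, the average of the $(a,s)$ term of (3) is at most
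$$\mathbb E_\omega\big[\alpha_{a,s}\beta_{a,s}\mathbf 1\{x_1\le s\le x_M\}\big]\le\frac M{\sqrt b}\|\alpha_{a,s}\|\|\beta_{a,s}\|.$$
Finally, orthogonality and (2) give $\sum_{a,s}\|\alpha_{a,s}\|^2\le\|f\|^2$ and $\sum_{a,s}\|\beta_{a,s}\|^2\le\|g\|^2$. One more application of Cauchy–Schwarz yields $|\mathbb E[fg]|\le\eta\|f\|\|g\|$. ∎

## 4. The complex: proof of Theorem 1

Choose
$$M=\lceil4K^2/\varepsilon\rceil,\quad b=\lceil(8M/\varepsilon)^2\rceil,\quad h=\lceil\nu^{-1}\ln(8/\varepsilon)\rceil,\quad r=\lceil\log_2(4K/\varepsilon)\rceil.$$
With $\kappa=K^2/M$, we have
$$\eta\le\varepsilon/4,\qquad\kappa\le\varepsilon/4,\qquad2^{-r}\le\varepsilon/(4K).\tag{4}$$

### 4.1 Definition

Each seed determines a *block*
$$B_\theta=\{(i,Z_i):i\in[M]\}\subseteq[M]\times V^t.$$
For a $K$-set $\tau$, let $w(\tau)\in\{0,\dots,W\}$ be the number of seeds with $\tau\subseteq B_\theta$. These weights define a weighted complex. We add labels to make it unweighted.

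Let $\Gamma=\mathbb Z_W\times\mathbb Z_W^r\times\mathbb Z_W^r$. For $1\le w\le W$, put
$$\Gamma_w=\{(e,y,z)\in\Gamma:\ e-y\cdot z\in\{0,\dots,w-1\}\}.$$
Then $|\Gamma_w|=w|\Gamma|/W$.

**The complex $X$** has vertex set $[M]\times V^t\times\Gamma$. Its top faces are the sets $\{(u,c_u):u\in\tau\}$ such that
$$|\tau|=K,\qquad w(\tau)\ge1,\qquad\sum_{u\in\tau}c_u\in\Gamma_{w(\tau)}.$$

Every $u\in[M]\times V^t$ satisfies $\sum_{\tau\ni u}w(\tau)=W\binom{M-1}{K-1}$. So every vertex $(u,c)$ lies in exactly
$$D=\sum_{\tau\ni u}|\Gamma|^{K-2}\cdot\frac{w(\tau)|\Gamma|}{W}=\binom{M-1}{K-1}|\Gamma|^{K-1}$$
top faces. They can be listed by exploring the balls of radius $hN$ in $G$ around the $t$ vertices occurring in $u$. We have $Q=M|\Gamma|$.

The number of top faces above $\tau$ is proportional to $w(\tau)$. A uniform top face can therefore be sampled as follows:

1. Choose a uniform seed $\theta$.
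2. Choose a uniform $K$-subset $\tau$ of $B_\theta$.
3. Choose uniform labels conditioned on their sum lying in $\Gamma_{w(\tau)}$.

Call this the *true* law. The *ideal* law omits the conditioning in step 3. Under both laws, any $K-1$ labels are independent and uniform given $\tau$. So the two laws agree on faces of size less than $K$. We analyse the ideal law first.

### 4.2 The ideal law

An ideal face of size $k$ is $T=\{(i,Z_i,c_i):i\in I\}$. Here $I$ is a uniform $k$-subset of $[M]$, and $I$, $\theta$ and the labels are independent. For a function $f$ on such faces, let $f_I(Z_I)$ be its average over the labels.

**Step 1: a face is nearly uncorrelated with the seed.** Let $s_I^2=\mathrm{Var}\,f_I(Z_I)$, so that $\mathbb E_Is_I^2\le\mathrm{Var}f$. For independent uniform $k$-sets $I,J$,
$$\mathrm{Var}\big(\mathbb E[f\mid\theta]\big)=\mathbb E_{I,J}\,\mathrm{Cov}\big(f_I(Z_I),f_J(Z_J)\big).$$
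If $I\cap J=\emptyset$, the covariance is at most $\eta s_Is_J$ by Proposition 5. Otherwise it is at most $(s_I^2+s_J^2)/2$. Given either set, the two meet with probability at most $\kappa$. Hence
$$\mathrm{Var}\big(\mathbb E[f\mid\theta]\big)\le(\eta+\kappa)\mathrm{Var}f.\tag{5}$$

**Step 2: mixing for a fixed seed.** Condition on $\theta$, and let $S$ be a uniform $\ell$-subset of $T$. We claim that, conditionally,
$$\rho(S,T)^2\le\ell/k.\tag{6}$$
This is the standard induction of [KO20], which we include for completeness.

Let $\mu_j$ be the squared norm, on mean-zero functions, of conditional expectation from size $j$ to size $j-1$. Then $\mu_1=0$. Let $g$ have mean zero on faces of size $j<K$, and let $U,U'$ be independent uniform $j$-subsets of a random face of size $j+1$.

With probability $1/(j+1)$ we have $U=U'$. Otherwise $U$ and $U'$ extend a random face $C$ of size $j-1$ by two distinct uniform unused indices, with independent labels. Given $C$, let $m_i$ be the average of $g$ over the extensions of $C$ with index $i$. The average of $m_im_{i'}$ over $i\ne i'$ is at most the square of the average of $m_i$. That square is $\mathbb E[g\mid C]^2$. Therefore
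$$\mathbb E[g(U)g(U')]\le\frac{1+j\mu_j}{j+1}\|g\|^2,$$
and so $\mu_{j+1}\le(1+j\mu_j)/(j+1)$. Induction gives $\mu_j\le(j-1)/j$. Multiplying over $\ell<j\le k$ proves (6).

**Step 3: the down-up walks.** By (4), (5), (6) and the law of total variance,
$$\mathbb E\,\mathrm{Var}(f\mid S)\ \ge\ \mathbb E\,\mathrm{Var}(f\mid S,\theta)\ \ge\ (1-\ell/k)\,\mathbb E\,\mathrm{Var}(f\mid\theta)\ \ge\ (1-\ell/k)(1-\varepsilon/2)\mathrm{Var}f.$$
That is,
$$\mathrm{gap}^{\rm ideal}_{k,\ell}\ge(1-\varepsilon/2)(1-\ell/k).\tag{7}$$

**Step 4: the swap walks.** Let $S,S'$ be as in Theorem 1(b), with disjoint index sets $I,J$. Let $f(S)$ and $g(S')$ have mean zero and norm one. Put $m_I=\mathbb E_\theta f_I(Z_I)$ and $m'_J=\mathbb E_\theta g_J(Z_J)$. Then
$$\mathbb E[f(S)g(S')]=\mathbb E_{I\cap J=\emptyset}\,\mathrm{Cov}\big(f_I(Z_I),g_J(Z_J)\big)+\mathbb E_{I\cap J=\emptyset}[m_Im'_J].$$
The first term has absolute value at most $\eta$, by Proposition 5 and Cauchy–Schwarz.

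For the second term, let $I,J$ be independent instead, so that $\mathbb E[m_Im'_J]=0$. Cauchy–Schwarz gives $|\mathbb E[m_Im'_J\mathbf 1\{I\cap J\ne\emptyset\}]|\le\kappa$. Since $\Pr[I\cap J=\emptyset]\ge1-\kappa$, the second term has absolute value at most $\kappa/(1-\kappa)$. By (4),
$$|\mathbb E_{\rm ideal}[f(S)g(S')]|\le\varepsilon/4+\varepsilon/3.\tag{8}$$

### 4.3 From the ideal law to the true law

The next lemma is the usual Fourier estimate for the inner product function.

**Lemma 6.** Fix $\tau$ with $w=w(\tau)\ge1$, and proper subsets $\tau_1,\tau_2$ of $\tau$. Let $f$ and $g$ be functions of the labels on $\tau_1$ and $\tau_2$ respectively. Then
$$|\mathbb E_{\rm true}[fg]-\mathbb E_{\rm ideal}[fg]|\le2^{-r}\|f\|\|g\|.$$

*Proof.* We first bound the average over $\Gamma_w$ of a nontrivial character
$$\chi(e,y,z)=\exp\big(2\pi\mathrm i(\xi_0e+\xi_1\cdot y+\xi_2\cdot z)/W\big).$$
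On $\Gamma_w$ we have $e=j+y\cdot z$, with $j\in\{0,\dots,w-1\}$, $y$ and $z$ independent and uniform. If $\xi_0=0$, the average is zero. Otherwise, averaging over $y$ bounds its absolute value by $\Pr_z[\xi_0z+\xi_1=0]\le2^{-r}$.

Hence the density $\varphi=(|\Gamma|/|\Gamma_w|)\mathbf 1_{\Gamma_w}$ has an expansion $\varphi=1+\sum_{\chi\ne1}\hat\varphi(\chi)\chi$ with $|\hat\varphi(\chi)|\le2^{-r}$. Also,
$$\mathbb E_{\rm true}[fg]=\mathbb E_{\rm ideal}\Big[fg\,\varphi\Big(\sum_{u\in\tau}c_u\Big)\Big].$$

If $\tau_1\cup\tau_2\ne\tau$, the two expectations in the lemma are equal. Otherwise, work under the ideal law and fix the labels on $\tau_1\cap\tau_2$. Let $U_1$ and $U_2$ be the sums of the labels on $\tau_1\setminus\tau_2$ and $\tau_2\setminus\tau_1$. Both sets are nonempty, so $U_1$ and $U_2$ are uniform in $\Gamma$. The labels on the two sets are independent, so the conditional error is at most
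$$2^{-r}\sum_{\chi\ne1}\big|\mathbb E[f\chi(U_1)]\big|\,\big|\mathbb E[g\chi(U_2)]\big|.$$
By Cauchy–Schwarz and Bessel's inequality, this is at most $2^{-r}$ times the product of the conditional norms of $f$ and $g$. Average over the fixed labels, using Cauchy–Schwarz again. ∎

By Cauchy–Schwarz, the same bound holds when $(\tau,\tau_1,\tau_2)$ is random and chosen before the labels.

*Proof of Theorem 1(a).* Under either law, $1-\mathrm{gap}_{k,\ell}$ is the maximum of $\mathbb E[f(S)f(S')]$ over mean-zero unit functions $f$ on $X_\ell$. Here $S,S'$ are independent uniform $\ell$-subsets of a random face of size $k$. Since $\ell<K$, the admissible functions are the same for both laws, and Lemma 6 applies. Using (4), (7) and $1-\ell/k\ge1/K$, we get
$$\mathrm{gap}_{k,\ell}\ge(1-\varepsilon/2)(1-\ell/k)-2^{-r}\ge(1-\varepsilon)(1-\ell/k).$$

*Proof of Theorem 1(b).* By (8) and Lemma 6, $\rho(S,S')\le\varepsilon/4+\varepsilon/3+2^{-r}\le\varepsilon$. ∎

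## 5. Double samplers: proof of Corollary 2

A weighted bipartite graph is an *$(\alpha,\beta)$-sampler* if, for every $[0,1]$-valued function $f$ on its lower side, the average of $f$ over the neighbours of a random upper vertex differs from $\mathbb Ef$ by at least $\alpha$ with probability at most $\beta$.

A *double sampler* [DHKLT] consists of a ground set $V_0$ and weighted families $V_1,V_2$ of its subsets, of sizes $m_1<m_2$. The three inclusion graphs between the layers must be samplers. In addition, for each $T\in V_2$, the inclusion graph between $\{S\in V_1:S\subset T\}$ and the elements of $T$ must be a sampler.

Choose an integer $m\ge\max\{2,1/(2\alpha^2\beta)\}$. Apply Theorem 1 with $K=m^2$ and $\varepsilon=1/m$, and take
$$(V_0,V_1,V_2)=(X_1,X_m,X_{m^2}).$$
Each of the three inclusion graphs has $\rho^2\le1-(1-1/m)^2\le2/m$. Since $\mathrm{Var}f\le1/4$, Chebyshev's inequality bounds the failure probability by $1/(2m\alpha^2)\le\beta$.

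Inside a fixed $T$, a random $S$ is a uniform $m$-subset. The average of $f$ over $S$ has variance at most $1/(4m)$, so the same bound holds.

All degrees are bounded independently of $|V|$, so $|V_1|,|V_2|=O(|V_0|)$. The distributions on $V_0$ and $V_2$ are uniform. ∎

## 6. The barrier: proof of Theorem 3

Let $\gamma=\mathrm{gap}_k$. We may assume $\gamma k^2\ge1152$. For a stationary step $(T,T')$ of the down-up walk and any function $f$,
$$\gamma\,\mathrm{Var}f\le\tfrac12\,\mathbb E\big(f(T)-f(T')\big)^2.\tag{9}$$
Call $f$ *$L$-Lipschitz* if it changes by at most $L$ in every step.

**Depth.** For $T\in X_k$, let $Y_T$ be the union of the geodesics of $G$ between points of $\phi(T)$. It lies in the ball of radius $2R$ around any one of these points, and that ball induces a tree. So $Y_T$ is a tree of diameter at most $R$, and its paths are geodesics of $G$. Consecutive faces $T,T'$ share a vertex, so $Y_T\cup Y_{T'}$ is also a tree.

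Put mass $1/k$ at $\phi(u)$ for each $u\in T$. For $v\in Y_T$, define
$$\delta_T(v)=1-\big(\text{largest mass of a component of }Y_T-v\big),$$
where an empty maximum is $0$. Put $\delta_T(v)=0$ for $v\notin Y_T$. We need four facts.

1. *Some vertex has $\delta_T(v)\ge1/2$.* Take a centroid of the weighted tree.
2. *Superlevel sets of $\delta_T$ at positive thresholds are connected.* Let $v$ lie strictly between $u$ and $u'$ in $Y_T$. A component of $Y_T-v$ misses one of them, say $u$. It then lies in a component of $Y_T-u$. So $\delta_T(v)\ge\min\{\delta_T(u),\delta_T(u')\}$.
3. *The set $\{\delta_T>1/3\}$ is a path.* Otherwise this subtree has three leaves. For each such leaf $v$, take the complement in $Y_T$ of the component of $Y_T-v$ containing the other two. These three sets are disjoint and each has mass greater than $1/3$, which is impossible.
4. *For each $v$, the function $T\mapsto\delta_T(v)$ is $1/k$-Lipschitz.* Computing $\delta_T$ in any tree containing $Y_T$ gives the same values. In $Y_T\cup Y_{T'}$, one step changes the mass of any set by at most $1/k$.

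**Choosing a scale.** Let $\delta^{(j)}_T$ be the $j$-th largest value of $\delta_T$ on $V(G)$, counted with multiplicity, and let it be $0$ for $j>|V(G)|$. It is $1/k$-Lipschitz. By (9), its variance is at most $1/(2\gamma k^2)\le1/2304$.

Let $m$ be the largest integer with $\mathbb E\,\delta^{(m)}_T\ge5/12$. Fact 1 gives $m\ge1$. By Chebyshev's inequality, each $\delta^{(j)}_T$ is within $1/24$ of its mean with probability at least $3/4$. So with probability at least $1/2$,
$$\delta_T^{(m)}\ge3/8\qquad\text{and}\qquad\delta_T^{(m+1)}\le11/24.\tag{10}$$

**Test functions.** For $v\in V(G)$, define the $2/k$-Lipschitz function
$$f_v(T)=\max\Big\{0,\ \min\Big\{\delta_T(v)-\tfrac13,\ \max_{\mathrm{dist}(u,v)\le m}\delta_T(u)-\delta_T^{(m+1)}\Big\}\Big\}.$$

If $f_v(T)>0$, then $v$ lies on the path $\{\delta_T>1/3\}$. It is also within distance $m$ of the subpath $\{\delta_T>\max(1/3,\delta_T^{(m+1)})\}$, which has at most $m$ vertices. So for each $T$, at most $3m$ of the values $f_v(T)$ are nonzero. Therefore
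$$\sum_v\tfrac12\,\mathbb E\big(f_v(T)-f_v(T')\big)^2\le\frac12\cdot6m\cdot\frac4{k^2}=\frac{12m}{k^2}.\tag{11}$$

When (10) holds, $\{\delta_T\ge3/8\}$ is a path with at least $m$ vertices that contains a centroid. At least $m$ of its vertices lie within distance $m$ of that centroid, and each of them has $f_v(T)\ge1/24$. Hence $\sum_v\mathbb Ef_v^2\ge m/1152$.

Finally, $f_v(T)>0$ implies $v\in Y_T$, so all of $\phi(T)$ lies within distance $R$ of $v$. By hypothesis 2, this has probability at most $1/2$. Cauchy–Schwarz then gives $\mathrm{Var}f_v\ge\frac12\mathbb Ef_v^2$, so
$$\sum_v\mathrm{Var}f_v\ge m/2304.$$
Summing (9) over $v$ and using (11) yields $\gamma\le12\cdot2304/k^2=27648/k^2$. ∎

**Remark.** Theorem 3 shows that the shuffles in Section 3 are necessary. If all the $\pi_i$ were one fixed bijection, projection to the first coordinate of $V^t$ would satisfy its hypotheses with $R=hN$, once $G$ has large enough girth. The gap would then be $O(1/k^2)$.
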